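\documentclass[12pt]{amsart}
\usepackage[OT2,T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Vb}{\overline V}
\newcommand{\ee}{\mathbf e}
\newcommand{\Hf}{H^1_{\mathrm f}}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Hom}{Hom}
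\DeclareMathOperator{\Lie}{Lie}

\numberwithin{equation}{section}
\newtheorem*{thma}{Theorem A}
\newtheorem*{corb}{Corollary B}
\newtheorem*{thmc}{Theorem C}
\newtheorem*{thmd}{Theorem D}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Tate--Shafarevich groups of modular Jacobians]{On the Tate--Shafarevich groups of modular Jacobians and the Brauer--Siegel problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove unconditionally that the Tate--Shafarevich groups in certain towers of modular Jacobians over $\QQ$ are larger than a fixed power of the exponential Faltings height. For every prime $p\geq 5$ and suitable $M$, the modular curve $X(N)$ with $N=Mp^n$ has a model over $\QQ$ whose Jacobian satisfies $\#\Sha\geq N^{cg}$ for large $n$, where $g$ is the genus and $c>0$ does not depend on $n$. The bound already holds for the $p$-primary part modulo its divisible subgroup. We obtain it by computing a twisted Selmer group in terms of congruences between newforms of opposite root numbers, and by measuring these congruences with a Radon transform over $\ZZ/p^n\ZZ$.
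\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, $p\geq 5$ is a fixed prime. This article concerns the order of magnitude of the Tate--Shafarevich group of the Jacobian of a modular curve of large level. For an abelian variety $A$ over $\QQ$ with exponential Faltings height $H(A)$, the Birch and Swinnerton-Dyer formula suggests comparing $\#\Sha(A)\cdot\mathrm{Reg}(A)$ with $H(A)$. Hindry \cite{Hi} made this precise, for varieties of fixed dimension, as an analogue of the Brauer--Siegel theorem. For a modular curve of level $N$ and genus $g$, the natural scale of $\log H$ is $g\log N$. One is thus led to ask whether $\log\#\Sha$ reaches this scale. We show that it does in towers of $p$-power level, and that the $p$-primary part alone is large enough.

Over function fields, Brauer--Siegel estimates are known in several families \cite{HP,Ul,AGTT}. Over number fields, Tate--Shafarevich groups have been known to be unbounded since Cassels \cite{Cas}; see \cite{Cr,FS} for higher dimensions, and \cite{dW} for conditional lower bounds for elliptic curves. For modular abelian varieties, Cremona--Mazur \cite{CM} and Agashe--Stein \cite{AS} construct individual classes from congruences with forms of positive rank. Stein \cite{St} transfers rational points to the Tate--Shafarevich group of a twist by a cyclic extension, and our construction is of the same kind. In the cyclotomic tower of an elliptic curve with supersingular reduction, the formulas of Kurihara and Kobayashi \cite{Ku,Ko} give Weil restrictions with $\log\#\Sha[p^\infty]$ proportional to the dimension, which is smaller than the logarithmic height by an unbounded factor. To our knowledge, no lower bound of order $g\log N$ was available for any family of modular Jacobians.

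We need some notation to state the results. Let $M$ be a positive integer prime to $p$ and put $N=Mp^n$. Let $U(N)\subset\GL_2(\widehat\ZZ)$ be the group of matrices $\gamma$ such that
\[
\gamma\equiv\begin{pmatrix}*&0\\0&1\end{pmatrix}\bmod M,\qquad
\gamma\equiv z\begin{pmatrix}\omega&0\\0&1\end{pmatrix}\bmod p^n
\]
for some $z\in 1+p\ZZ_p$ and $\omega\in\mu_{p-1}\subset\ZZ_p^\times$. The determinant maps the image of $U(N)$ modulo $N$ isomorphically onto $(\ZZ/N\ZZ)^\times$. Hence the modular curve $X_N$ attached to $U(N)$ is a geometrically connected curve over $\QQ$, and it is a model of the classical curve $X(N)$. Write $J_N$ for its Jacobian and $g_N\asymp N^3$ for its genus. For an abelian variety $A$ over a number field $F$, let $\Sha_p(A/F)$ be the quotient of $\Sha(A/F)[p^\infty]$ by its maximal divisible subgroup. This group is finite, and conjecturally equal to $\Sha(A/F)[p^\infty]$.

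Proposition~\ref{prop:prime} provides infinitely many auxiliary primes $\ell\equiv1\pmod p$, depending only on $p$. We fix one of them and let $L$ be the subfield of $\QQ(\mu_\ell)$ of degree $p$.

\begin{thma}
Fix $M$ and $0<\theta<1$. Suppose that either
\begin{itemize}
\item[(i)] $F=\QQ$ and $19\ell^2$ divides $Mp$, or
\item[(ii)] $F=L$ and $19$ divides $Mp$.
\end{itemize}
Then there is $c>0$ such that, for all large $n$, the group $\Sha_p(J_N/F)$ has a subgroup isomorphic to
\[
\left(\ZZ/p^{\lfloor\theta n\rfloor}\ZZ\right)^{\lceil c\,g_N\rceil}.
\]
\end{thma}

This is Theorem~\ref{thm:main}. For $p=19$, case (ii) includes the curves $X(19^n)$ themselves. Combining the theorem with an upper bound for the height gives the following statement (Corollary~\ref{cor:BS}).

\begin{corb}
In case \textup{(i)} there is $c>0$ such that, for all large $n$,
\[
\#\Sha_p(J_N/\QQ)\geq N^{c\,g_N}\qquad\text{and}\qquad \#\Sha_p(J_N/\QQ)\geq H(J_N)^{c}.
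\]
\end{corb}

The number $19$ appears because we work with the newforms that are congruent modulo $p$ to the elliptic curve $X_0(19)$. Let $T$ be the part of the $p$-adic Tate module that they cut out at level $\Gamma(p^n)$, with trivial central character (see \S\ref{ss:hecke}). It factors as $T=\cV\otimes_\TT\cM$, where $\cV$ is a Galois representation of rank two over a local Hecke algebra $\TT$. Let $\cM^\pm\subset\cM$ be the saturated submodule belonging to the forms of root number $\pm1$. The finite group
\[
C=\cM/(\cM^+\oplus\cM^-)
\]
measures the congruences between forms of opposite signs. Put $\cO=\ZZ_p[\mu_p]$ and let $\psi:\Gal(L/\QQ)\to\cO^\times$ be a character of order $p$.

\begin{thmc}
For every $n\geq1$ the Selmer group of $T$ is divisible, while the Selmer group of $T\otimes\cO(\psi)$ is finite and sits in an exact sequence
\[
0\lra\cM^-/p\cM^-\lra\Sel(T\otimes\cO(\psi))\lra C\otimes\cO\lra0.
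\]
\end{thmc}

This is Theorem~\ref{thm:selmer}. Its proof has two ingredients. The Bloch--Kato condition at $p$ is one of the two isotropic lines in a hyperbolic plane, and the root number decides which one. This is an instance of the local sign decomposition of Burungale, Kobayashi, Nakamura and Ota \cite{BKNO}; we deduce the case we need from Nekov\'a\v r's parity theorem. Next, the twist by $\psi$ is an infinitesimal deformation modulo $p$. It moves the global cohomology off both lines as soon as a certain height pairing is non-zero, and we choose $\ell$ to make it so. It then remains to show that $C$ is large.

\begin{thmd}
For every $0<\theta<1$ there is $c>0$ such that, for all large $n$, the group $C$ has a subgroup isomorphic to $(\ZZ/p^{\lfloor\theta n\rfloor}\ZZ)^{\lceil cp^{3n}\rceil}$.
\end{thmd}

This is contained in Theorem~\ref{thm:cong}. By the Godement--Jacquet functional equation, certain signed sums over planes in $\PGL_2(\ZZ/p^n\ZZ)$ act on $\cM^\pm$ as multiples of $p^{n-4}$. On a free module these sums are far from being divisible by $p^{n-4}$. We prove this by the polynomial method at roots of unity, which Dhar--Dvir \cite{DD} and Arsovski \cite{Ar} developed for the Kakeya problem over finite rings and over $\ZZ_p$.

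\begin{rem}
Corollary B is a weak form of the Brauer--Siegel lower bound, for the Tate--Shafarevich group alone. Our exponent $c$ is small and depends on $p$ and $M$, and we do not estimate the regulator. The argument uses the action of the full congruence subgroup at $p$, so it does not give the analogous bound for $J_0(N)$.
\end{rem}

\section{Selmer groups and modular curves}

\subsection{Selmer groups}
By a \emph{lattice} we mean a free $\ZZ_p$-module $T$ of finite rank with a continuous action of $G_\QQ$ that is unramified almost everywhere. Its Selmer group $\Sel(T)\subset H^1(\QQ,T\otimes\QQ_p/\ZZ_p)$ consists of the classes whose restriction at each place $v$ lies in the image of $\Hf(\QQ_v,T[1/p])$. Let $\Sha(T)$ be the quotient of $\Sel(T)$ by its maximal divisible subgroup. Both are additive functors of $T$. If $A$ is an abelian variety over $\QQ$, then $\Sel(T_pA)$ is the usual $p^\infty$-Selmer group \cite[Example 3.11]{BK}, so that $\Sha(T_pA)=\Sha_p(A/\QQ)$.

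For a finite abelian $p$-group $X$ and $k\geq1$, let $s_k(X)$ be the number of cyclic factors of $X$ of order at least $p^k$. Equivalently, it is the minimal number of generators of $p^{k-1}X$. It is additive on direct sums and does not increase on passing to a subgroup or a quotient. For a subgroup $X'\subset X$ we have
\begin{equation}\label{eq:sk}
s_k(X)\leq s_k(X')+s_1(X/X'),
\end{equation}
because $X$ is generated by $X'$ and $s_1(X/X')$ further elements.

\begin{lemma}\label{lem:transfer}
Let $\alpha:T_1\to T_2$ and $\alpha':T_2\to T_1$ be morphisms of lattices such that $\alpha'\alpha$ is $p^d$ times an automorphism. Then $s_k(\Sha(T_2))\geq s_{k+d}(\Sha(T_1))$ for all $k$.
\end{lemma}

\begin{proof}
The image of $\Sha(T_2)$ under $\alpha'$ contains $p^d\Sha(T_1)$.
\end{proof}

\subsection{Modular curves}
For a compact open subgroup $U\subset\GL_2(\mathbb A_f)$, let $Y_U\subset X_U$ be the open and the complete modular curve over $\QQ$. Put
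\[
\mathcal H(U)=H^1_{\text{\rm\'et}}(X_{U,\overline\QQ},\ZZ_p(1))\cong H_1(X_U(\CC),\ZZ_p).
\]
This is the Tate module of $\mathrm{Pic}^0(X_U)$. The pull-back maps are injective, and the union of the $\mathcal H(U)$ carries commuting actions of $G_\QQ$ and $\GL_2(\mathbb A_f)$. Let $e_U$ denote averaging over $U$. For $g\in\GL_2(\mathbb A_f)$ and $U'\subset U$ we have
\begin{equation}\label{eq:trace}
g\,\mathcal H(U)=\mathcal H(gUg^{-1}),\qquad [U:U']\,e_U\,\mathcal H(U')\subset\mathcal H(U).
\end{equation}
Fix an isomorphism $\overline\QQ_p\cong\CC$. If $U$ contains the scalars $\widehat\ZZ^\times$, then
\begin{equation}\label{eq:ES}
\mathcal H(U)\otimes\overline\QQ_p\cong\bigoplus_f V_f\otimes\pi_f^U .
\end{equation}
Here $f$ runs over the newforms of weight two and trivial character, $\pi_f=\otimes_v\pi_{f,v}$ is the associated representation of $\GL_2(\mathbb A_f)$, and $V_f$ is the associated Galois representation with cyclotomic determinant. We write $w(f)$ for the sign in the functional equation of $L(f,s)$.

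\subsection{The residual representation}\label{ss:E}
Let $E=X_0(19)$ and $\Vb=E[p]$. The curve $E$ has minimal discriminant $-19^3$, split multiplicative reduction at $19$, analytic rank zero and $E(\QQ)\cong\ZZ/3\ZZ$. Its only rational isogenies of prime degree have degree $3$, and the analytic order of its Tate--Shafarevich group is $1$ \cite{Cre}. We use the following consequences.
\begin{itemize}
\item[(a)] \emph{$\Vb$ is ramified at $19$, and $G_\QQ$ acts on it through all of $\GL_2(\FF_p)$.} Indeed $p\nmid3$, so the image of inertia at $19$ has order divisible by $p$. Since $\Vb$ is irreducible, \cite[Proposition 15]{Se} applies.
\item[(b)] \emph{$E(\QQ_v)[p]=0$ for $v\in\{19,p\}$.} By Tate's uniformization, the order of the torsion subgroup of $E(\QQ_{19})$ divides $18\cdot3$. For $p\neq19$, the torsion of $E(\QQ_p)$ injects into $E(\FF_p)$, whose order is divisible by $3$ and less than $3p$.
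\item[(c)] \emph{The $p$-Selmer group of $E$ is zero.} Indeed, the $p$-part of the Birch and Swinnerton-Dyer formula holds for curves of conductor less than $5000$ and analytic rank at most one with $E[p]$ irreducible \cite{Mi}.
\end{itemize}
Put $\Sigma=\{19,p,\infty\}$. For a finite set of places $S$, let $G_S$ be the Galois group of the maximal extension of $\QQ$ unramified outside $S$.

\begin{lemma}\label{lem:residual}
Let $S\supset\Sigma$ be finite, with $E(\QQ_v)[p]=0$ for all finite $v\in S$.

\textup{i)} The cohomology $H^*(\QQ_v,\Vb)$ vanishes for finite $v\in S\setminus\{p\}$. The cohomology $H^*(\QQ_p,\Vb)$ is concentrated in degree one, where it has dimension two.

\textup{ii)} The cohomology $H^*(G_S,\Vb)$ is concentrated in degree one, where it has dimension one, and $\res_p$ is injective on it.
\end{lemma}

\begin{proof}
Part i) follows from local duality and the local Euler characteristic formula. A class in $H^1(G_S,\Vb)$ killed by $\res_p$ is then locally trivial at every place of $S$, so it is zero by (c). Poitou--Tate duality and i) now give $H^2(G_S,\Vb)=0$. The global Euler characteristic formula gives $\dim H^1(G_S,\Vb)=1$.
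\end{proof}

\subsection{Hecke algebras}\label{ss:hecke}
Put $K_i=1+p^iM_2(\ZZ_p)$. Let $U^p\subset\prod_{v\neq p}\GL_2(\ZZ_v)$ be the group of matrices that are upper triangular modulo $19$; we impose no condition if $p=19$. For $n\geq1$ set
\[
U_n=U^p\times\ZZ_p^\times K_n,\qquad G=\PGL_2(\ZZ/p^n\ZZ),\qquad P=\ker\big(G\to\PGL_2(\FF_p)\big).
\]
The group $G$ acts on $\mathcal H(U_n)$, as do the Hecke operators $T_r$ for primes $r\notin\Sigma$. Let $\fm$ be the ideal generated by $p$ and the $T_r-a_r(E)$. Put $T=\mathcal H(U_n)_\fm$, and let $\TT$ be the $\ZZ_p$-algebra of endomorphisms of $T$ generated by the $T_r$. The newform of $E$ contributes to $T$. Thus $\TT$ is a reduced local ring, finite and flat over $\ZZ_p$, with residue field $\FF_p$. We identify its $\overline\QQ_p$-valued points with a set $\mathcal F$ of newforms.

Since $\Vb$ is absolutely irreducible, there is a free $\TT$-module $\cV$ of rank two with a continuous action of $G_\Sigma$ that lifts $\Vb$ and specializes to $V_f$ at each $f\in\mathcal F$ \cite{Ca}. Its determinant is cyclotomic, so the Weil pairing lifts to a perfect alternating pairing $\cV\times\cV\to\TT(1)$. The map $\TT[G_\Sigma]\to\mathrm{End}_\TT(\cV)$ is surjective by Nakayama's lemma, and its kernel kills $T$ by \eqref{eq:ES}. Morita equivalence gives
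\begin{equation}\label{eq:morita}
T=\cV\otimes_\TT\cM
\end{equation}
for a $\TT[G]$-module $\cM$. The $f$-eigenspace of $\cM\otimes\overline\QQ_p$ is a sum of copies of $\pi_{f,p}^{K_n}$.

\begin{prop}\label{prop:free}
The module $\cM$ is non-zero and free over $\ZZ_p[P]$. Its rank over $\ZZ_p$ is $O(p^{3n})$.
\end{prop}

\begin{proof}
The map $Y_{U_n}(\CC)\to Y_{U_1}(\CC)$ is an unramified covering with group $P$, because $\Gamma(p)$ is torsion-free. Since $\#P=p^{3n-3}$, the bound on the rank follows.

As $\SL_2(\FF_p)$ is perfect, there is a prime $r\equiv1\pmod{19p^n}$ with $a_r(E)\not\equiv2\pmod p$. The operator $T_r-r-1$ does not lie in $\fm$. It kills $H_0(Y_{U_1}(\CC),\FF_p)$ and the cuspidal divisors of $X_{U_n}$. Hence $T=H_1(Y_{U_n}(\CC),\ZZ_p)_\fm$. By d\'evissage and Nakayama's lemma we also get $H_0(Y_{U_1}(\CC),W)_\fm=0$ for every finitely generated right $\ZZ_p[P]$-module $W$.

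The curve $Y_{U_1}$ is affine, so it has no homology in degree two. The functor $W\mapsto H_1(Y_{U_1}(\CC),W)_\fm$ is therefore exact, and so it equals $W\mapsto W\otimes_{\ZZ_p[P]}T$. Thus $T$ is flat over the local ring $\ZZ_p[P]$. Its direct summand $\cM$ is flat and finitely generated, hence free.
\end{proof}

\begin{define}
Let $\cM^\pm$ be the intersection of $\cM$ with the sum of the $f$-eigenspaces for which $w(f)=\pm1$. The \emph{congruence module} is $C=\cM/(\cM^+\oplus\cM^-)$.
\end{define}

Root numbers are invariant under Galois conjugation, so $C$ is a finite $\TT[G]$-module.

\section{Galois cohomology and a height pairing modulo $p$}

In this section we prove Theorem C. We use the following form of base change. Let $R$ be a local ring finite over $\ZZ_p$, and let $W$ be a finite free $R$-module with a continuous action of $G_S$ or of $G_{\QQ_v}$. Its cohomology is computed by a perfect complex of $R$-modules, compatibly with extension of scalars \cite[Proposition 1.6.5]{FK}. Suppose that the residual cohomology is concentrated in degree one. Then this complex is a free module placed in degree one, and
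\begin{equation}\label{eq:bc}
H^1(W\otimes_RX)=H^1(W)\otimes_RX
\end{equation}
for every finitely generated $R$-module $X$. By passage to the limit, the same holds for $X[1/p]$ and $X\otimes\QQ_p/\ZZ_p$.

\subsection{Two isotropic lines}
By Lemma~\ref{lem:residual}, the $\TT$-module $H^1(G_\Sigma,\cV)$ is free of rank one. Fix a generator $\kappa$ and put $e_-=\res_p\kappa$. The module $H^1(\QQ_p,\cV)$ is free of rank two, and Tate duality gives a perfect symmetric pairing $\langle\,,\rangle$ on it. The vector $e_-$ is non-zero modulo $\fm$. It is isotropic by the global reciprocity law, since the other places of $\Sigma$ contribute nothing.

Choose $u$ with $\langle e_-,u\rangle=1$ and put $e_+=u-\frac12\langle u,u\rangle e_-$. Then
\[
H^1(\QQ_p,\cV)=\TT e_-\oplus\TT e_+,\qquad\langle e_\pm,e_\pm\rangle=0,\qquad\langle e_-,e_+\rangle=1 .
\]

\begin{prop}\label{prop:lines}
For $f\in\mathcal F$, the space $\Hf(\QQ_p,V_f)$ is spanned by the image of $e_+$ if $w(f)=1$, and by the image of $e_-$ if $w(f)=-1$.
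\end{prop}

\begin{proof}
The space $\Hf(\QQ_p,V_f)$ is its own annihilator \cite[Proposition 3.8]{BK}. A hyperbolic plane has only two isotropic lines, so this space is spanned by $e_-$ or by $e_+$. The group $H^1(G_\Sigma,V_f)$ is spanned by $\kappa$. Hence $\Hf(\QQ,V_f)$ has dimension one in the first case and is zero in the second. Finally, $(-1)^{\dim\Hf(\QQ,V_f)}=w(f)$ for every newform of weight two with trivial character and every odd $p$, by \cite[Theorem B]{Ne13}.
\end{proof}

\subsection{The auxiliary prime}
Let $\overline\kappa$ be a generator of $H^1(G_\Sigma,\Vb)$, and write $\FF_p[\varepsilon]=\FF_p[X]/(X^2)$. The pairing in iii) below is the height of $\overline\kappa$ with respect to a tamely ramified character. Such heights go back to Mazur and Tate \cite{MT}; for the description of heights by first order deformations, see \cite[Chapter 11]{Ne06}.

\begin{prop}\label{prop:prime}
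There are infinitely many primes $\ell\equiv1\pmod p$, $\ell\neq19$, with the following properties. Here $L\subset\QQ(\mu_\ell)$ has degree $p$, the map $\lambda:\Gal(L/\QQ)\to\FF_p$ is any isomorphism, and $S=\Sigma\cup\{\ell\}$.

\textup{i)} The primes $p$ and $19$ split completely in $L$.

\textup{ii)} $a_\ell(E)\equiv0\pmod p$.

\textup{iii)} Let $\widetilde\kappa\in H^1\big(G_S,\Vb\otimes\FF_p[\varepsilon](1+\varepsilon\lambda)\big)$ be a lift of $\overline\kappa$. Using \textup{i)}, write $\res_p\widetilde\kappa=\res_p\overline\kappa+\varepsilon y_p$ with $y_p\in H^1(\QQ_p,\Vb)$. Then $\langle y_p,\res_p\overline\kappa\rangle\neq0$.
\end{prop}

\begin{proof}
Put $F_1=\QQ(E[p])$ and $F_2=\QQ(\mu_p,p^{1/p},19^{1/p})$. The extension $F_2/\QQ(\mu_p)$ is abelian and $\SL_2(\FF_p)$ is perfect. So there is $\sigma_0\in G_\Sigma$ that fixes $F_2$ and has trace zero on $\Vb$. Since $\sigma_0-1$ is invertible on $\Vb$, we can represent $\overline\kappa$ by a cocycle $x$ with $x(\sigma_0)=0$.

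The group $H^2(G_\Sigma,\mu_p)$ injects into the group of families of local invariants with sum zero. The class of $x\cup x$ has invariant zero away from $p$, so it vanishes. Choose a cochain $z:G_\Sigma\to\mu_p$ with $dz=x\cup x$. Writing the Weil pairing additively as $(\,,)$, this means
\begin{equation}\label{eq:z}
z(gh)=z(g)+g\,z(h)-(x(g),g\,x(h)).
\end{equation}

The restriction of $x$ to the subgroup fixing $F_1$ is an equivariant homomorphism. It is non-zero because $H^1(\GL_2(\FF_p),\Vb)=0$, and hence it is surjective. Choose $\tau_1,\tau_2$ in this subgroup with $(x(\tau_1),x(\tau_2))\neq0$, and define $\tau$ by $\tau_1\tau_2=\tau\tau_2\tau_1$. The commutator $\tau$ fixes $F_1F_2$ and satisfies $x(\tau)=0$. From \eqref{eq:z} we get
\[
z(\tau)=-2(x(\tau_1),x(\tau_2))\neq0,\qquad z(\tau\sigma_0)=z(\tau)+z(\sigma_0).
\]
Thus one of $\sigma_0$ and $\tau\sigma_0$, call it $\sigma$, fixes $F_2$, has trace zero on $\Vb$, and satisfies $x(\sigma)=0$ and $z(\sigma)\neq0$.

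Take a finite quotient of $G_\Sigma$ through which $x$, $z$ and the action on $F_1F_2$ factor. By the Chebotarev density theorem, infinitely many primes $\ell\notin\Sigma$ have a decomposition group whose Frobenius element maps to $\sigma$ in this quotient. Such an $\ell$ satisfies ii) and splits completely in $F_2$. Therefore $\ell\equiv1\pmod p$, and $p$ and $19$ are $p$th powers modulo $\ell$, which gives i). On this decomposition group $x$ vanishes, and $z$ is a non-zero unramified homomorphism to $\mu_p$.

For iii), represent $\widetilde\kappa$ by a cocycle $x+\varepsilon y$. The cocycle condition reads $dy=-\lambda\cup x$. It follows that
\[
y\cup x-\lambda\cup z
\]
is a $2$-cocycle on $G_S$ with values in $\mu_p$. We compute its local invariants. At $p$ we have $\lambda=0$, so the invariant is $\langle y_p,\res_p\overline\kappa\rangle$. If $p\neq19$, the invariant at $19$ is zero, because there $\lambda=0$ and $H^1(\QQ_{19},\Vb)=0$. At $\ell$ the cocycle is $-\lambda\cup z$. Here $\lambda$ is ramified and $z$ is the Kummer class of a unit that is not a $p$th power, so the invariant is non-zero. The invariants add up to zero, and iii) follows.
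\end{proof}

From now on $\ell$, $L$, $\lambda$ and $S$ are as in the proposition. They do not depend on $n$. We have $\#E(\FF_\ell)\equiv2\pmod p$, so Lemma~\ref{lem:residual} applies to $S$. Let $\zeta\in\cO=\ZZ_p[\mu_p]$ be a primitive $p$th root of unity, and put $\varpi=\zeta-1$ and $\psi=\zeta^\lambda$.

\subsection{The twisted Selmer group}

\begin{thm}\label{thm:selmer}
We have $\Sel(T)\cong\cM^-\otimes\QQ_p/\ZZ_p$, and there is a $G$-equivariant exact sequence
\[
0\lra\cM^-/p\cM^-\lra\Sel(T\otimes\cO(\psi))\lra C\otimes\cO\lra0.
\]
In particular, $\Sel(T\otimes\cO(\psi))=\Sha(T\otimes\cO(\psi))$.
\end{thm}

\begin{proof}
The ring $\TT_\cO=\TT\otimes\cO$ is local. By Lemma~\ref{lem:residual} and \eqref{eq:bc}, the module $H^1(G_S,\cV\otimes\cO(\psi))$ is free of rank one over $\TT_\cO$, and it has a generator $\kappa_\psi$ congruent to $\kappa$ modulo $\varpi$. Since $\psi$ is trivial at $p$, we can write
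\[
\res_p\kappa_\psi=a\,e_-+\varpi b\,e_+,\qquad a\in1+\varpi\TT_\cO,\quad b\in\TT_\cO .
\]
The quotient $\TT_\cO/(\fm,\varpi^2)$ is $\FF_p[\varepsilon]$, with $\varpi\mapsto\varepsilon$ and $\psi\mapsto1+\varepsilon\lambda$. Proposition~\ref{prop:prime} iii), applied to the image of $\kappa_\psi$, shows that $b$ is a unit.

Put $D=\cM\otimes\cO\otimes\QQ_p/\ZZ_p$, and let $D^\pm\subset D$ be the submodules defined in the same way from $\cM^\pm$. Let $W=T\otimes\cO(\psi)\otimes\QQ_p/\ZZ_p$. By \eqref{eq:morita} and \eqref{eq:bc},
\[
H^1(G_S,W)=\kappa_\psi\otimes D,\qquad H^1(\QQ_p,W)=(e_-\otimes D)\oplus(e_+\otimes D),
\]
and $H^1(\QQ_v,W)=0$ for the other $v\in S$. By Proposition~\ref{prop:lines}, the local condition at $p$ is $(e_-\otimes D^-)\oplus(e_+\otimes D^+)$. The units $a$ and $b$ preserve $D^\pm$. Therefore
\[
\Sel(T\otimes\cO(\psi))\cong\{u\in D^-:\ \varpi u\in D^+\}.
\]
Since $D^-$ is divisible, multiplication by $\varpi$ maps this group onto $D^+\cap D^-$, with kernel $D^-[\varpi]\cong\cM^-/p\cM^-$. The intersection $D^+\cap D^-$ is isomorphic to the kernel of $D^+\oplus D^-\to D$, which is $C\otimes\cO$. This gives the exact sequence.

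For the untwisted lattice the same computation applies with $\res_p\kappa=e_-$. The only condition left is $u\in\cM^-\otimes\QQ_p/\ZZ_p$.
\end{proof}

\section{Congruences between forms of opposite signs}

In this section we assume that $n\geq5$ and prove Theorem D.

\subsection{Root numbers and sums over planes}
Every element of $P$ has a unique representative modulo $p^n$ of the form
\[
g(x)=\begin{pmatrix}1+px_0&px_1\\px_2&1\end{pmatrix},\qquad x=(x_0,x_1,x_2)\in(\ZZ/p^{n-1}\ZZ)^3 .
\]
For integers $t,a_1,a_2$, let $\Pi_{t,a}\in\ZZ[P]$ be the sum of the $g(x)$ over the plane
\[
x_0=t+pa_1x_1+pa_2x_2,
\]
and put $r_{t,a}=\Pi_{t,a}-\Pi_{t+p^{n-2},a}$.

\begin{prop}\label{prop:GJ}
We have $r_{t,a}(\cM^+\oplus\cM^-)\subset p^{n-4}\cM$ for all $t$ and $a$.
\end{prop}

\begin{proof}
We express the local root number as a non-abelian Gauss sum, as in \cite{BF}. Let $f\in\mathcal F$ and $\pi=\pi_{f,p}$. Let $\ee$ be an additive character of $\QQ_p$ with kernel $\ZZ_p$. For a Schwartz function $\Phi$ on $M_2(\QQ_p)$ put $\widehat\Phi(y)=\int\Phi(x)\ee(-\tr xy)\,dx$, where $M_2(\ZZ_p)$ has volume one. The functional equation of Godement and Jacquet \cite[Theorem 3.3]{GJ} states that
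\[
\int\widehat\Phi(g)\pi(g^{-1})|\det g|^{\frac32-s}d^\times g=\gamma(s,\pi)\int\Phi(g)\pi(g)|\det g|^{s+\frac12}d^\times g .
\]
Since $\pi$ has trivial central character and $L(s,\pi)$ has no pole at $s=\frac12$, the value $\gamma(\frac12,\pi)$ is the local root number $\epsilon(\pi)=\pm1$.

Let $\beta\in\GL_2(\ZZ_p)$, and take $\Phi(x)=\ee(p^{-n}\tr\beta x)$ on $K_1$ and $\Phi=0$ elsewhere. Then $\widehat\Phi$ is supported on $p^{-n}\beta K_{n-1}$, and
\[
\widehat\Phi(p^{-n}\beta h)=p^{-4}\,\ee\big(p^{-n}\tr\beta(1-h)\big),\qquad h\in K_{n-1}.
\]
Both integrals have compact support in $\GL_2(\QQ_p)$, so we may set $s=\frac12$. We obtain the following identity of operators on $\pi^{K_n}$:
\begin{equation}\label{eq:gauss}
\sum_{g\in K_1/K_n}\ee(p^{-n}\tr\beta g)\,g=\epsilon(\pi)\,p^{2n-4}\,\vartheta_\beta,
\end{equation}
where
\[
\vartheta_\beta=\sum_{h\in K_{n-1}/K_n}\ee\big(p^{-n}\tr\beta(1-h)\big)\,h^{-1}\beta^{-1}\in\ZZ[\mu_p][G].
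\]

Now take
\[
\beta=\begin{pmatrix}1&-pa_2\\-pa_1&-1-pt\end{pmatrix},\qquad\text{so that}\qquad\tr\beta g(x)=p(x_0-t-pa_1x_1-pa_2x_2).
\]
On the left of \eqref{eq:gauss} write $g=zg(x)$ with $z\in(1+p\ZZ_p)/(1+p^n\ZZ_p)$. For $m\in\ZZ_p$, the sum of $\ee(p^{-n}zm)$ over $z$ is $p^{n-1}\ee(p^{-n}m)$ if $p^{n-1}\mid m$, and is zero otherwise. Put $\zeta_0=\ee(1/p)$. Applying \eqref{eq:gauss} to $i\beta$ for $1\leq i\leq p-1$, we get
\[
\sum_{j\bmod p}\zeta_0^{ij}\,\Pi_{t+jp^{n-2},a}=\epsilon(\pi)\,p^{n-3}\,\vartheta_{i\beta}.
\]
Multiply by $1-\zeta_0^{-i}$ and sum over $i$. The left side becomes $p\,r_{t,a}$. Hence, on $\pi^{K_n}$,
\begin{equation}\label{eq:radon}
r_{t,a}=\epsilon(\pi)\,p^{n-4}\,\vartheta,\qquad\vartheta=\sum_{i=1}^{p-1}(1-\zeta_0^{-i})\,\vartheta_{i\beta}.
\end{equation}
The element $\vartheta$ does not depend on $f$. It lies in $\ZZ[G]$, since it is the trace of $(1-\zeta_0^{-1})\vartheta_\beta$ from $\QQ(\mu_p)$ to $\QQ$.

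It remains to observe that $w(f)/\epsilon(\pi_{f,p})$ is the same for all $f\in\mathcal F$. This is clear if $p=19$, because then $f$ is unramified away from $p$. If $p\neq19$, then $19$ divides the level of $f$ exactly once, by \S\ref{ss:E}(a). The local root number at $19$ is $-a_{19}(f)=\pm1$. Modulo $p$, the number $a_{19}(f)$ is the eigenvalue of Frobenius on the inertia coinvariants of $\Vb$, so it does not depend on $f$. Thus \eqref{eq:radon} shows that $r_{t,a}$ acts on each of $\cM^+$ and $\cM^-$ as $\pm p^{n-4}\vartheta$.
\end{proof}

\subsection{The span of the planes}
Let $I$ be the subgroup of $(\ZZ/p^{n-4}\ZZ)[P]$ generated by the $r_{t,a}$. The next proof uses the method of \cite{DD,Ar}.

\begin{prop}\label{prop:planes}
Let $0<\theta<1$ and $k=\lfloor\theta n\rfloor$. Then $s_k(I)\gg_{p,\theta}p^{3n}$ for large $n$.
\end{prop}

\begin{proof}
Let $\xi$ be a primitive $p^{n-1}$th root of unity, and put $\eta=\xi^p$ and $B=\lfloor(1-\theta)p^{n-2}/3\rfloor$. Let $\Lambda$ be the module of $\ZZ_p[\xi]$-valued functions on $\{0,\dots,B-1\}^2$. Define a $\ZZ_p$-linear map
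\[
\Xi:\ZZ_p[P]\to\Lambda,\qquad\Xi\Big(\sum_x\phi(x)g(x)\Big)(x_1,x_2)=\sum_{x_0}\phi(x_0,x_1,x_2)\,\xi^{x_0}.
\]
We have $\Xi(r_{t,a})=(1-\xi^{p^{n-2}})\,\xi^t\eta^{a_1x_1+a_2x_2}$. The $\ZZ_p$-span $\Lambda'$ of these functions is a $\ZZ_p[\xi]$-module. It contains $p\,Q_{j_1}(x_1)Q_{j_2}(x_2)$ for all $j_1,j_2$, where
\[
Q_j(x)=\prod_{i=0}^{j-1}(\eta^x-\eta^i).
\]
For $0\leq j,x<B$, the quotient $Q_j(x)/Q_j(j)$ is the Gaussian binomial coefficient $\binom xj_\eta\in\ZZ[\eta]$. It is $0$ for $x<j$ and $1$ for $x=j$. So the functions $\binom{x_1}{j_1}_\eta\binom{x_2}{j_2}_\eta$ form a basis of $\Lambda$.

We now bound the valuation of $Q_j(j)$. Put $m=n-2$, so that $\eta$ has order $p^m$, and normalize $v_p(p)=1$. For $j<B$,
\[
v_p(Q_j(j))=\sum_{i=1}^j\frac{p^{v_p(i)}}{p^m-p^{m-1}}
=\frac{j+\sum_{h=1}^{m-1}(p^h-p^{h-1})\lfloor j/p^h\rfloor}{p^m-p^{m-1}}
\leq\frac{j(m+1)}{p^m}\leq\frac{(1-\theta)n}3 .
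\]
Hence $\Lambda'\supset p^d\Lambda$ with $d=\lceil2(1-\theta)n/3\rceil+1$. For large $n$ we have $n-4-d\geq k$. The image of $I$ in $\Lambda/p^{n-4}\Lambda$ contains $p^d\Lambda/p^{n-4}\Lambda$, and therefore
\[
s_k(I)\geq\mathrm{rank}_{\ZZ_p}\Lambda=(p-1)p^{n-2}B^2.\qedhere
\]
\end{proof}

\subsection{The size of the congruence module}
Let $\Delta$ be the group of matrices $\diag(\omega,1)$ with $\omega\in\mu_{p-1}$. We regard it as a subgroup of $\GL_2(\ZZ_p)$ and of $G$.

\begin{thm}\label{thm:cong}
Let $0<\theta<1$ and $k=\lfloor\theta n\rfloor$. Then $s_k(C^\Delta)\gg_{p,\theta}p^{3n}$ for large $n$.
\end{thm}

\begin{proof}
By Proposition~\ref{prop:free} there is a surjection of $\ZZ_p[P]$-modules $\rho:\cM\to\ZZ_p[P]$. To $r\in I$ attach the linear form on $\cM$ that sends $m$ to the coefficient of the identity in $r\rho(m)$. By Proposition~\ref{prop:GJ}, this form factors through $C$. If $\rho(m)=g^{-1}$, its value at $m$ is the coefficient of $g$ in $r$. We thus obtain an injection
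\[
I\hookrightarrow\Hom(C,\ZZ/p^{n-4}\ZZ).
\]
Proposition~\ref{prop:planes} now gives $s_k(C)\gg p^{3n}$.

It remains to compare the eigenspaces of $\Delta$. For $i\in\ZZ/(p-1)\ZZ$, let $C_i\subset C$ be the subgroup on which $\diag(\omega,1)$ acts by $\omega^i$. Let $u=\left(\begin{smallmatrix}1&p\\0&1\end{smallmatrix}\right)\in P$, an element of order $p^{n-1}$, and put
\[
\nu=\sum_{\omega\in\mu_{p-1}}\omega^{-1}u^\omega .
\]
Conjugation by $\diag(\omega,1)$ multiplies $\nu$ by $\omega$, so $\nu C_i\subset C_{i+1}$. Moreover $\nu\equiv(p-1)(u-1)$ modulo $(u-1)^2$, so $\nu$ is a unit multiple of $u-1$. Hence $C_{i+1}/\nu C_i$ is a quotient of $\cM/(u-1)\cM$. By Proposition~\ref{prop:free}, the latter is a free $\ZZ_p$-module of rank $O(p^{2n})$. From \eqref{eq:sk} we get $s_k(C_{i+1})\leq s_k(C_i)+O(p^{2n})$, and so
\[
s_k(C)\leq(p-1)\,s_k(C_0)+O(p^{2n}).
\]
Since $C_0=C^\Delta$, the theorem follows.
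\end{proof}

\section{Main results}

\subsection{Twisting operators}
We fix $M$ such that $19$ divides $Mp$, and put $N=Mp^n$. The Tate module of $J_N$ is $\mathcal H(U(N))$. Put $U'=U^p\times\ZZ_p^\times\Delta K_n$. This group contains $U(N)$ with index independent of $n$. Since the order of $\Delta$ is prime to $p$, we have $T^\Delta=\mathcal H(U')_\fm$. Let $e_\fm$ be the projection of $\mathcal H(U')$ onto this direct summand, and put
\[
T_\psi=T^\Delta\otimes\cO(\psi).
\]

\begin{prop}\label{prop:twist}
Let $T'$ be one of the following lattices:
\begin{itemize}
\item[(i)] $T_pJ_N\otimes\cO$, with trivial action on $\cO$, assuming that $\ell^2$ divides $M$;
\item[(ii)] $T_p\big(\mathrm{Res}_{L/\QQ}(J_N)_L\big)$.
\end{itemize}
Then there are morphisms $\alpha:T_\psi\to T'$ and $\alpha':T'\to T_\psi$ such that $\alpha'\alpha$ is $p^d$ times an automorphism, with $d$ independent of $n$.
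\end{prop}

\begin{proof}
In case (ii) we have $T'=T_pJ_N\otimes\ZZ_p[\Gal(L/\QQ)]$. On the first factor we use the inclusion of $T^\Delta$ and the map $[U':U(N)]e_\fm e_{U'}$. On the second we use the projection $\ZZ_p[\Gal(L/\QQ)]\to\cO(\psi)$ and the equivariant map in the other direction that sends $1$ to $p-\sum_\sigma\sigma$. The composite is multiplication by $p\,[U':U(N)]$.

We turn to case (i). For $U\subset\GL_2(\widehat\ZZ)$, the geometric components of $X_U$ are indexed by $\widehat\ZZ^\times/\det U$, and $G_\QQ$ permutes them through the cyclotomic character. So, whenever $\det U\equiv1\pmod\ell$, there is a locally constant $\mu_p$-valued function $\phi$ on $X_{U,\overline\QQ}$ on which $G_\QQ$ acts by $\psi$. The group $\GL_2(\widehat\ZZ)$ acts on $\phi$ by $\chi\circ\det$, for a Dirichlet character $\chi$ modulo $\ell$ of order $p$. Let $n(x)=\left(\begin{smallmatrix}1&x/\ell\\0&1\end{smallmatrix}\right)\in\GL_2(\QQ_\ell)$ and put
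\[
\tau=\sum_{x=1}^{\ell-1}\chi(x)\,n(x),\qquad\tau'=\sum_{x=1}^{\ell-1}\chi(x)^{-1}n(-x).
\]
After inverting $p$, define
\[
\alpha_0(v)=\phi\cdot\tau v,\qquad\alpha_0'(v')=e_\fm e_{U'}\tau'(\phi^{-1}v').
\]

Let $v\in T_\psi$, and let $h=\left(\begin{smallmatrix}a&b\\c&d'\end{smallmatrix}\right)\in\GL_2(\ZZ_\ell)$ with $\ell^2\mid c$. Then $h\,n(x)\in n(ax/d')\GL_2(\ZZ_\ell)$. Since $v$ is fixed by $\GL_2(\ZZ_\ell)$, the element $h$ acts on $\tau v$ by $\chi(d'/a)$, and on $\alpha_0(v)$ by $\chi(d')^2$. Hence $\alpha_0(v)$ is fixed by $U(N)$. It follows that $\alpha_0$ and $\alpha_0'$ are Galois equivariant maps between $T_\psi[1/p]$ and $T'[1/p]$. The operators $\tau$, $\tau'$ and $\phi^{\pm1}$ preserve integrality and change the level only at $\ell$, in a way that does not depend on $n$. By \eqref{eq:trace}, both maps become integral after multiplication by a power of $p$ independent of $n$.

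We compute the composite. For $t\not\equiv0\pmod\ell$, the sum of $\chi(x/y)$ over non-zero residues with $x-y=t$ is $-1$. Thus
\[
\tau'\tau v=(\ell-1)v-\sum_{t=1}^{\ell-1}n(t)v .
\]
Each $n(t)$ here lies in the double coset of $\diag(\ell,\ell^{-1})$. This double coset has degree $\ell(\ell+1)$ and acts on $v$ as $T_\ell^2-(\ell+1)$. Therefore
\[
\alpha_0'\alpha_0=(\ell-1)\,\frac{(\ell+1)^2-T_\ell^2}{\ell(\ell+1)} .
\]
By Proposition~\ref{prop:prime} ii), the fraction is congruent to $2$ modulo $\fm$, so it is a unit of $\TT$.
\end{proof}

\subsection{Tate--Shafarevich groups}

\begin{thm}\label{thm:main}
Let $F=L$, or let $F=\QQ$ and assume that $\ell^2$ divides $M$. For every $0<\theta<1$ there is $c>0$ such that, for all large $n$,
\[
s_{\lfloor\theta n\rfloor}\big(\Sha_p(J_N/F)\big)\geq c\,g_N .
\]
\end{thm}

\begin{proof}
Choose $\theta<\theta'<1$. Taking $\Delta$-invariants in Theorem~\ref{thm:selmer}, we see that $\Sha(T_\psi)$ surjects onto $C^\Delta\otimes\cO$. Theorem~\ref{thm:cong} gives $s_{\lfloor\theta'n\rfloor}(\Sha(T_\psi))\gg p^{3n}$.

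Let $T'$ and $d$ be as in Proposition~\ref{prop:twist}. For large $n$ we have $\lfloor\theta n\rfloor+d\leq\lfloor\theta'n\rfloor$, so Lemma~\ref{lem:transfer} gives $s_{\lfloor\theta n\rfloor}(\Sha(T'))\gg p^{3n}$. In case (i), $\Sha(T')$ is a sum of $p-1$ copies of $\Sha_p(J_N/\QQ)$. In case (ii), it is $\Sha_p(J_N/L)$ by Shapiro's lemma. Since $g_N\leq N^3=M^3p^{3n}$, the theorem follows.
\end{proof}

\subsection{Comparison with the Faltings height}
Let $\Omega\subset H^0(X_N,\Omega^1)$ be the lattice of invariant differentials on the N\'eron model of $J_N$ over $\ZZ$, and let $\omega_1,\dots,\omega_{g_N}$ be a basis. We put
\[
H(J_N)=\det\Big(\frac i2\int_{X_N(\CC)}\omega_a\wedge\overline{\omega_b}\Big)^{-1/2}.
\]
The other usual normalizations change $\log H(J_N)$ by $O(g_N)$. The stable Faltings height is at most $\log H(J_N)$, so what follows applies to it as well.

\begin{prop}\label{prop:height}
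For $N\geq7$ we have $\log H(J_N)\leq g_N(2\log N+6)$.
\end{prop}

\begin{proof}
We use the standard method of bounding Petersson norms from below by Fourier coefficients. Put $K=\QQ(\mu_N)$, and let $\mathcal J$ be the N\'eron model of $J_N$ over the ring of integers $\cO_K$. The trace map from $\mathrm{Res}_{K/\QQ}(J_N)_K$ to $J_N$ extends to N\'eron models. So $\tr_{K/\QQ}\omega(v)\in\ZZ$ for all $\omega\in\Omega$ and $v\in\Lie\mathcal J$. The different of $K$ divides $N$, and hence $N\omega$ is a regular differential on $\mathcal J$.

The curve $(X_N)_K$ has a model over $\cO_K$ that is smooth along the cusps. The cusps are sections, and the completion along each of them is $\cO_K[[t]]$ with $t=q^{1/N}$ \cite[Theorem 10.9.1]{KM}. By the N\'eron mapping property, the expansion of $N\omega$ at a cusp $s$ has the form
\[
N\omega=\sum_{m\geq1}a_{m,s}(\omega)\,t^{m-1}dt,\qquad a_{m,s}(\omega)\in\cO_K .
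\]
For an embedding $\sigma:K\to\CC$, extend $\sigma\circ a_{m,s}$ to a linear form $a^\sigma_{m,s}$ on $\Omega\otimes\CC$. The discs $|t|<e^{-2\pi/N}$ around the cusps of $X_N(\CC)$ are disjoint. Integrating over them and averaging over $\sigma$, we obtain
\[
\frac i2\int_{X_N(\CC)}\omega\wedge\overline\omega\ \geq\ \frac{\pi e^{-4\pi}}{N^4}\,Q(\omega),\qquad Q(\omega)=\sum_\sigma\sum_s\sum_{m\leq N}|a^\sigma_{m,s}(\omega)|^2 .
\]
If $Q(\omega)=0$, then $\omega$ vanishes to order at least $N$ at each cusp. The number of cusps times $N$ is the degree of $X(N)\to X(1)$, which exceeds $2g_N-2$, so $\omega=0$. Thus $Q$ is a positive definite Hermitian form. Its Gram matrix on $\Omega$ has integer entries, being sums of traces of algebraic integers, so its determinant is at least one. We conclude that $H(J_N)^{-2}\geq(\pi e^{-4\pi}N^{-4})^{g_N}$.
\end{proof}

\begin{cor}\label{cor:BS}
Assume that $19\ell^2$ divides $Mp$. Then, for large $n$,
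\[
\log\#\Sha_p(J_N/\QQ)\ \gg\ g_N\log N\ \geq\ \tfrac13\log H(J_N),
\]
where the implied constant is positive and depends only on $p$ and $M$.
\end{cor}

\begin{proof}
Theorem~\ref{thm:main} with $\theta=\frac12$ gives $\log\#\Sha_p(J_N/\QQ)\geq c\,g_N\lfloor n/2\rfloor\log p$, which is the first inequality. The second follows from Proposition~\ref{prop:height}.
\end{proof}

\end{document}
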